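\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rb}{\bar\rho}
\newcommand{\pb}{\bar p}
\newcommand{\hb}{\bar h}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\tA}{\tilde{\mathsf{A}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\numberwithin{equation}{section}

\begin{document}

\title{\LARGE Local and Global Well-Posedness of Dynamics of\\ Viscous Gaseous Stars without Symmetry}
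\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vacuum free boundary problem of the compressible Navier-Stokes-Poisson system in three dimensions with no symmetry assumption. It is locally well-posed for all $\gamma\geq1$, with no prescribed vacuum rate and no compatibility condition. For all $\gamma>\frac43$, solutions starting near a Lane-Emden star are global, retain the physical vacuum, and converge to the rigidly rotating star with the same mass and angular momentum. The excess energy decays like $t^{-(2-1/\gamma)}$. Both this range of $\gamma$ and this rate are optimal.
\end{abstract}

\section{Formulation and Notation}\label{s1}

A viscous gaseous star occupying a moving domain $\Omega(t)\subset\R^3$ obeys
\begin{equation}\label{NSP}
\begin{split}
\rho_t+\dv(\rho u)&=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla p&=-\rho\nabla\Phi+\dv S(\nabla u),\qquad \Phi=-|x|^{-1}*\rho ,
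\end{split}
\end{equation}
where $p=A\rho^\gamma$ and $S(\nabla u)=\mu(\nabla u+\nabla u^T)+\lambda(\dv u)I$. The viscosities are constants with $\mu>0$ and $2\mu+3\lambda>0$, and we put $\nu=2\mu+\lambda$. The boundary moves with the gas and is free of stress:
\begin{equation}\label{bc}
(S(\nabla u)-pI)\,n_{\Omega(t)}=0\quad\text{on }\partial\Omega(t).
\end{equation}

Let $h(\rho)=\frac{A\gamma}{\gamma-1}\rho^{\gamma-1}$ be the enthalpy. A \emph{rigidly rotating star} is a solution with $u=\omega e\times x$, $|e|=1$, and
\begin{equation}\label{star}
h(\rho)+\Phi-\tfrac12\omega^2|e\times x|^2=\text{const}\quad\text{on }\{\rho>0\}.
\end{equation}
The radial solutions with $\omega=0$ are the Lane-Emden stars, which have finite radius when $\gamma>\frac65$ \cite{Ch}. We fix one of them, $\rb$, and choose units in which it fills the unit ball $B$. Write $r=|y|$, $n=y/r$, $d=1-r$, $\alpha=\frac1{\gamma-1}$. Then $\hb=h(\rb)\in C^2(\overline B)$ and
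\[
-\partial_r\hb\approx r,\qquad \hb\approx d,\qquad\rb\approx d^\alpha,\qquad\pb=A\rb^\gamma\approx d^{\alpha+1}.
\]
The linear vanishing of the enthalpy is the physical vacuum condition.

We describe the gas by its flow map $\eta(t,\cdot):\Omega\to\Omega(t)$ on a fixed bounded connected $C^2$ domain $\Omega$, carrying a reference density $\rho_0$. Set $v=\eta_t$, $F=\nabla\eta=(\partial_j\eta_i)$, $J=\det F$ and $p_0=A\rho_0^\gamma$, so that $\rho\circ\eta=\rho_0/J$ and $u\circ\eta=v$. A hat denotes evaluation at a second point $\hat y$. The viscous stress, the pressure and the gravity become
\[
\Sigma=S(\nabla vF^{-1})\cof F,\qquad P(\eta)=p_0J^{-\gamma}\cof F,\qquad
g(\eta)=\int\hat\rho_0\,\frac{\Gamma(Q\eta)}{|y-\hat y|^2}\,d\hat y,
\]
where $\Gamma(x)=x/|x|^3$ and $Qf=(f-\hat f)/|y-\hat y|$. For $\varphi\in H^1(\Omega)$ let
\[
\langle\sA_\eta v,\varphi\rangle=\int\Sigma:\nabla\varphi,\qquad
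\langle\mathsf F(\eta),\varphi\rangle=\int\rho_0g(\eta)\cdot\varphi-P(\eta):\nabla\varphi .
\]
Then (\ref{NSP}) with (\ref{bc}) reads
\begin{equation}\label{L}
\eta_t=v,\qquad\rho_0v_t+\sA_\eta v+\mathsf F(\eta)=0\ \text{ in }(H^1)^*,\qquad(\eta,v)|_{t=0}=(\eta_0,v_0).
\end{equation}

Jang \cite{J} proved local well-posedness for spherically symmetric motions with physical vacuum; her system is the radial case of (\ref{NSP}), (\ref{bc}) with $\lambda=0$. She raised the questions of global existence, of stability, and of removing the symmetry. Within spherical symmetry, Lane-Emden stars are unstable for $\frac65<\gamma<\frac43$ by Jang and Tice \cite{JT}, and asymptotically stable for $\frac43<\gamma<2$ by Luo, Xin and Zeng \cite{LXZ}, who left three-dimensional perturbations open. Radial results for general pressure laws are in \cite{CLW}, and for degenerate viscosities, including large data, in \cite{WZZ1,WZZ2}. Without symmetry, local solutions were constructed by Secchi \cite{S} away from vacuum and by Liu and Yuan \cite{LY} for heat-conducting gas. Gui, Wang and Wang \cite{GWW} obtained them, without compatibility conditions, for a periodic layer with physical vacuum, $\gamma=2$, no gravity, and twelve conormal derivatives. The nonradial stability theorems \cite{R,LWZ} for inviscid stars assume that global solutions exist. Axisymmetric linear stability of rotating viscous stars is studied in \cite{CLW2}. We know of no earlier global existence theorem for strong solutions near a Lane-Emden star outside spherical symmetry.

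We now define the solution space. Fix
\[
3<q<6,\qquad\vartheta:=\tfrac32-\tfrac3q<s<1,\qquad\beta:=1-s+\vartheta<1,
\]
and let $\mathbb E_T$ be the space with norm
\[
\|t^{-s/2}v\|_{L^2(0,T;H^1)}+\|t^{1-s/2}v_t\|_{L^2(0,T;H^1)}+\|t^{\beta/2}v\|_{L^2(0,T;W^{2,q})}.
\]
It embeds in $L^1(0,T;W^{2,q})$. A map in $W^{2,q}(\Omega)$ is \emph{admissible} if it is injective with $J>0$ on $\overline\Omega$. A \emph{strong solution} is a solution of (\ref{L}) with $v\in\mathbb E_T$, with every $\eta(t)$ admissible, and with $\|\sqrt{\rho_0}(v(t)-v_0)\|_{L^2}\to0$ as $t\to0$.

\begin{theorem}\label{local}
Let $\gamma\geq1$. Let $\rho_0\geq0$, $\rho_0\not\equiv0$, $\rho_0^\gamma\in W^{1,q}(\Omega)$, let $\eta_0$ be admissible, and let $v_0\in H^s(\Omega)$. Then (\ref{L}) has a unique strong solution on some interval $[0,T]$. The same $T$ serves for all nearby data $(e^\theta\rho_0,\eta_0,v_0)$, and $v\in\mathbb E_T$ depends smoothly on $(\theta,\eta_0,v_0)\in W^{1,q}\times W^{2,q}\times H^s$.
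\end{theorem}

Taking $q$ near $3$ allows every $s>\frac12$. The density may vanish on any part of the boundary or of the interior.

For the global result take $\Omega=B$, $q=4$, $s=\frac78$. Rotations act on functions by $f\mapsto f\circ R^{-1}$, on vector fields by $f\mapsto Rf\circ R^{-1}$, and likewise on tensors. Let $Z_1,Z_2,Z_3$ be the generators and $Z^I$ their products. Given $\rho_0=e^\theta\rb$, $\eta_0$ and $v_0$, put
\begin{equation}\label{eps}
\eps=\sum_{|I|\leq4}\big\{\|Z^I\theta\|_{W^{1,4}}+\|Z^I(\eta_0-\id)\|_{W^{2,4}}+\|Z^Iv_0\|_{H^1}\big\}.
\end{equation}
After a Galilean transformation, $\int\rho_0\eta_0=\int\rho_0v_0=0$. Write the angular momentum as $\int\rho_0\eta_0\times v_0=\ell e$ with $|e|=1$. The physical energy is
\[
E(t)=\int_{\Omega(t)}\Big(\frac12\rho|u|^2+\frac p{\gamma-1}+\frac12\rho\Phi\Big)dx .
\]

\begin{theorem}\label{global}
Let $\gamma>\frac43$. There are $\eps_0,\delta_0,C>0$ such that for $\eps\leq\eps_0$ the strong solution is global and has the following properties.

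\emph{(i)} There are rotations $R(t)$ about $e$ with $\sup_{t\geq0}\|R(t)^{-1}\eta(t)-\id\|_{W^{1,\infty}}\leq C\eps$. In particular $\rho^{\gamma-1}\approx\mathrm{dist}(x,\partial\Omega(t))$ uniformly in time.

\emph{(ii)} There are a bi-Lipschitz map $\eta_\infty$, with Jacobian $J_\infty$, and a number $\omega_\infty$ such that, for $t\geq1$ and every $b<2-\frac1\gamma$,
\begin{gather*}
\|R(t)^{-1}\eta(t)-\eta_\infty\|_{W^{1,4}}+\|\rho_0/J(t)-\rho_0/J_\infty\|_{L^\infty}\leq C\eps\,t^{-\delta_0},\\
\|v(t)-\omega_\infty e\times\eta(t)\|_{H^1}\leq C_b\,\eps\,t^{-b/2}.
\end{gather*}
The density $\rho_\infty=(\rho_0/J_\infty)\circ\eta_\infty^{-1}$ is an axisymmetric solution of (\ref{star}) with $\omega=\omega_\infty$. It depends only on the mass and on $\ell e$. If $\ell=0$, it is the Lane-Emden star of that mass.

\emph{(iii)} $0\leq E(t)-E(\infty)\leq C\eps^2t^{-(2-1/\gamma)}$ for $t\geq1$. There are data with arbitrarily small $\eps$ for which $\liminf_{t\to\infty}t^{2-1/\gamma}(E(t)-E(\infty))>0$.
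\end{theorem}

The range of $\gamma$ cannot be enlarged. For $\frac65<\gamma<\frac43$ the star is unstable \cite{JT}. For $\gamma=\frac43$ all dilations of $\rb$ with the same mass are steady, so (ii) fails. We make no claim about global existence for large data.

There are two main difficulties. First, in Lagrangian variables the equilibria form an infinite-dimensional manifold, because particles can be relabeled, and the flow drifts along it. We therefore split $\eta=Y+\zeta$, where $Y$ is an exact equilibrium and $\zeta$ is a gradient. On gradients the linearized force is elliptic with weight $\pb$. Second, at depth $d$ the gas relaxes only at the rate $d^{\alpha+1}$. Hence $\|\nabla v\|_{L^\infty}$ is only of order $1/t$, which is not integrable. We show that the tangential derivatives decay slightly faster than $1/t$, and that the normal derivative obeys a damped ordinary differential equation along each particle path.

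Several ideas come from earlier work. Coordinates along and across a manifold of equilibria are used in \cite{PSZ} for finite-dimensional manifolds. Pairing a decaying low norm with a weaker bound on a high norm follows Guo and Tice \cite{GT}. Separate boundary and interior estimates appear in \cite{J}, and a pointwise estimate away from the center appears in \cite{LXZ}. We also use Routh's amended potential, the effective viscous flux \cite{H}, time weights in place of compatibility conditions \cite{GLLZ}, and Angenent's parameter trick \cite{An}.

The a priori estimates come first. Section \ref{s2} constructs the splitting. Sections \ref{s3}, \ref{s4} and \ref{s5} contain the energy, boundary and interior estimates, which are combined in Section \ref{s6}. Theorem \ref{local} is proved in Section \ref{s7}, independently of these sections, and Theorem \ref{global} in Section \ref{s8}.

\section{Decomposition of the Flow Map}\label{s2}

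In Sections \ref{s2}--\ref{s6} we assume $\gamma>\frac43$, that is $0<\alpha<3$, and $\eps>0$ small. We consider a solution on $[0,T]$ whose data have norm (\ref{eps}) at most $C\eps$, and which satisfies
\begin{equation}\label{reg}
Z^Iv\in H^1(0,T;H^1)\cap L^2(0,T;W^{2,4})\ \ (|I|\leq4),\qquad\|\sqrt{\rho_0}\,v_t(0)\|_{L^2}\lesssim\eps .
\end{equation}
This is justified in Section \ref{s8}. Constants never depend on $T$ or $\eps$.

\medskip\noindent{\bf The rotating frame.} Testing (\ref{L}) with $a$ and $a\times\eta$, $a\in\R^3$, shows that momentum and angular momentum are conserved. Let
\[
\mathcal J(\eta)=\int\rho_0\,\eta\times(e\times\eta),\qquad\mathcal I(\eta)=e\cdot\mathcal J(\eta)=\int\rho_0|e\times\eta|^2,\qquad\omega(\eta)=\ell/\mathcal I(\eta).
\]
Let $R(t)$ rotate about $e$ with angular velocity $\omega(\eta(t))$, with $R(0)=I$. Until Section \ref{s7} we write $\eta$ for $R^{-1}\eta$ and $v$ for its time derivative, and we set $\xi=\eta-\id$. Then
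\begin{gather}
\rho_0(v_t+\cC)+\sA_\eta v+V'(\eta)=0,\qquad\cC=2\omega e\times v+\omega_te\times\eta,\label{eq}\\
\int\rho_0\eta=\int\rho_0v=0,\qquad\int\rho_0\,\eta\times v=\ell e-\omega(\eta)\mathcal J(\eta)\ \perp\ e,\label{mom}
\end{gather}
where
\[
V(\eta)=\int\frac{p_0J^{1-\gamma}}{\gamma-1}-\frac12\iint\frac{\rho_0\hat\rho_0}{|\eta-\hat\eta|}+\frac{\ell^2}{2\mathcal I(\eta)}+\frac12\Big|\int\rho_0\eta\Big|^2 .
\]
The last term and its derivative vanish on the solution; it is added to remove the translations. The force $V'(\eta)$ is $\mathsf F(\eta)$ with $g$ replaced by $\tilde g(\eta)=g(\eta)+\omega^2e\times(e\times\eta)+\int\rho_0\eta$. Define
\[
\cH(\eta)=h(\rho_0/J)+\Psi(\eta),\qquad\Psi(\eta)=-\int\frac{\hat\rho_0\,d\hat y}{|\eta-\hat\eta|}-\frac{\omega^2}2|e\times\eta|^2+\eta\cdot\int\rho_0\eta .
\]
Then $\nabla\Psi=F^T\tilde g$, and for $\eta\in W^{2,4}$,
\begin{equation}\label{VH}
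V'(\eta)=\rho_0F^{-T}\nabla\cH(\eta).
\end{equation}

\medskip\noindent{\bf Norms.} Let $\|\cdot\|$ and $\|\cdot\|_*$ be the norms of $L^2(B)$ and $(H^1)^*$. We write $|f|_j$, $|f|_{1,j}$, $|f|_{*,j}$ for the sum over $|I|\leq j$ of the norms of $Z^If$ in $L^2$, $H^1$, $(H^1)^*$, and
\[
|\zeta|_{w,j}=|\pb\nabla\zeta|_j+|\rb\zeta|_j .
\]
The subscript $\tau$ denotes components or derivatives tangent to the spheres $r=\text{const}$. Put $\|f\|_\sharp=\int_{1/2}^1\sup_{|y|=r}|f|\,dr$. Since $H^2(S^2)\subset L^\infty$,
\begin{equation}\label{sob}
\|f\|_\sharp\lesssim|f|_2,\qquad\|f_1f_2\|_\sharp\lesssim|f_1|_2|f_2|_2,\qquad\sup_{r\geq1/2}(|f|+|\nabla_\tau f|)\lesssim|f|_{1,3}.
\end{equation}
We also use $|\cdot|_j$ on $B\times B$, with the diagonal action of rotations and the measure $d\pi=|y-\hat y|^{-2}dy\,d\hat y$. There $|Qf|_j\lesssim|f|_{1,j}$. On both $B$ and $B\times B$,
\begin{equation}\label{moser}
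|f_1f_2|_j\lesssim\|f_1\|_{L^\infty}|f_2|_j+|f_1|_j\|f_2\|_{L^\infty}.
\end{equation}
To see this, apply Moser's product inequality on $SO(3)$ along each orbit and integrate.

Fix a smooth radial cutoff $\chi$, equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq\frac34$. For $0\leq\kappa\leq1$ define spaces by the norms
\begin{align*}
\|G\|_{\cM_\kappa}&=\|G\|_{L^\infty}+\|\chi G\|_{W^{1,4}}+|G|_3+\kappa|G|_4,\qquad
\|\xi\|_{\cX_\kappa}=\|\xi\|_{L^\infty}+\|\nabla\xi\|_{\cM_\kappa},\\
\|H\|_{\cQ_\kappa}&=\inf_{H=\phi+\hb G}\big\{\|\phi\|_{W^{1,\infty}}+|\phi|_{1,3}+\kappa|\phi|_{1,4}+\|G\|_{\cM_\kappa}\big\}.
\end{align*}
Let $\cX=\cX_0$, and let $\cQ^0=H^1+\hb L^2$ with the analogous norm. By (\ref{moser}), $\cM_\kappa$ is a Banach algebra uniformly in $\kappa$. The parameter $\kappa$ will produce estimates that are linear in the highest norm.

\medskip\noindent{\bf Linearization.} Let $\sA=\sA_\id$, and let $L=V''(\id)$ and $\Lambda=\cH'(\id)$, computed at $\theta=0$, $\ell=0$. Put $k=1/h'(\rb)=\alpha\rb/\hb\approx d^{\alpha-1}$ and $\sigma_\varphi=-\dv(\rb\varphi)$. Integration over spheres gives
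\begin{equation}\label{kb}
H^1\subset L^2(k\,dy),\qquad\sup_y\int\hat k\,|y-\hat y|^{-2}d\hat y<\infty .
\end{equation}
Thus for $\varphi\in H^1$, $\sigma_\varphi$ belongs to the Hilbert space $\mathfrak D=\{\sigma:\int\sigma^2/k<\infty,\ \int\sigma=0\}$. Differentiating $\cH$, (\ref{VH}) and $V$ at the Lane-Emden star, we find
\begin{gather}
\Lambda\varphi=\frac{\sigma_\varphi}k+\mathcal K\sigma_\varphi,\qquad\mathcal K\sigma=-|y|^{-1}*\sigma+y\cdot\int\hat y\hat\sigma,\qquad\langle L\varphi,\psi\rangle=\int\sigma_\psi\,\Lambda\varphi,\label{L1}\\
\begin{split}
\langle L\varphi,\psi\rangle={}&\int\pb\big((\gamma-1)\dv\varphi\dv\psi+\partial_i\varphi_j\partial_j\psi_i\big)\\
&+\frac12\int\Gamma'(Q\,\id)\big[\rb\hat{\rb}(\varphi-\hat\varphi)\big]\cdot Q\psi\,d\pi+\int\rb\varphi\cdot\int\rb\psi .
\end{split}\label{L2}
\end{gather}
Let $\cG$ be the closure of $\{\nabla\psi:\psi\in C^\infty(\overline B)\}$ in $L^2(\rb\,dy)$, and $\Pi$ the orthogonal projection onto $\cG$. Then $\sigma_{\Pi\varphi}=\sigma_\varphi$. All these operators commute with rotations. We shall use the following elementary fact: if $\int\rb w\cdot\nabla\psi=\int\rb G\psi$ for all $\psi\in C^\infty(\overline B)$, then along each ray
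\begin{equation}\label{ray}
(w\cdot n)(r)=\frac1{r^2\rb(r)}\int_r^1\rb\,(G+\dv w_\tau)\,\tilde r^2d\tilde r .
\end{equation}

\begin{lemma}\label{proj}
$\Pi$ is bounded on the unweighted space $L^2(B)$.
\end{lemma}

\begin{proof}
It suffices to prove a uniform bound on each isotypic component of the rotation action. Invariant fields are gradients. So let $f\in L^2$ have degree $l\geq1$. Then $\Pi f=\nabla\psi$, where $\psi$ is a spherical harmonic of degree $l$ on every sphere. Let $w=f-\nabla\psi$. In $L^2$ of the sphere of radius $r$ we have $\|\nabla_\tau\psi\|\approx\frac lr\|\psi\|$ and $\|\dv w_\tau\|\lesssim\frac lr\|w_\tau\|$.

Let $m=(\hb+M/l)^{-\alpha}$, so that $|\nabla m|\lesssim lm/M$. From $\int\rb w\cdot\nabla(m\psi)=0$ we get
\[
\int\rb m|\nabla\psi|^2=\int\rb mf\cdot\nabla\psi+\int\rb\psi\,w\cdot\nabla m .
\]
For a large fixed $M$ this yields $\int\rb m|\nabla\psi|^2\lesssim\int\rb m|f|^2\lesssim\|f\|^2$. Hence for small $\delta>0$,
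\begin{equation}\label{deep}
\|\nabla\psi\|_{L^2(d\geq\delta/l)}\leq C_\delta\|f\|.
\end{equation}

Consider the shell $O=\{d<\delta/l\}$. By (\ref{ray}) and the Cauchy-Schwarz inequality, $w\cdot n=O(d^{(1-\alpha)/2})$ for fixed $l$. This is integrable because $\alpha<3$. So $\psi$ is bounded on $O$ and $w_\tau\in L^2(O)$. Since $\rb$ decreases in $r$, (\ref{ray}) now gives $\|w\cdot n\|_{L^2(O)}\lesssim\delta\|w_\tau\|_{L^2(O)}$, whence
\[
\|\partial_r\psi\|_{L^2(O)}\lesssim\|f\|+\delta l\|\psi\|_{L^2(O)}.
\]
Integrating $\partial_r\psi$ from the shell $\delta/l<d<2\delta/l$ and using (\ref{deep}), we also have
\[
l\|\psi\|_{L^2(O)}\leq C_\delta\|f\|+C\delta\|\partial_r\psi\|_{L^2(O)}.
\]
A small fixed $\delta$ concludes the proof.
\end{proof}

The next lemma is the classical linear stability of the star; see \cite{LZ} and the references there. We include a proof.

\begin{lemma}\label{coer}
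For $\sigma\in\mathfrak D$, $\ \mathfrak q(\sigma):=\int\sigma^2/k+\int\sigma\mathcal K\sigma\gtrsim\int\sigma^2/k$.
\end{lemma}

\begin{proof}
By (\ref{kb}) the second term is a Hilbert-Schmidt form on $\mathfrak D$. So it is enough to show $\mathfrak q(\sigma)>0$ when $\sigma\neq0$ is $f(r)$ times a spherical harmonic of degree $l$.

On such functions the Newton kernel acts through $\frac{4\pi}{2l+1}\min(r,\hat r)^l/\max(r,\hat r)^{l+1}$, which is positive and strictly decreasing in $l$. Differentiating $\hb-|y|^{-1}*\rb=\text{const}$ shows that the kernel with $l=1$ maps $f_1=-\partial_r\rb>0$ to $f_1/k$. By Schur's test, $\int\sigma(|y|^{-1}*\sigma)\leq\int\sigma^2/k$ for $l\geq1$, with equality only if $l=1$ and $f$ is a multiple of $f_1$. In that case $\int y\sigma\neq0$. Hence $\mathfrak q(\sigma)>0$ for $l\geq1$.

If $\sigma\in\mathfrak D$ is radial, smooth and compactly supported, then $\sigma=\sigma_\varphi$ with $\varphi=a(r)y$ and $r^3\rb a=-\int_0^r\sigma\tilde r^2d\tilde r$. Differentiating $V((1+ta)y)$ twice in $t$ and integrating by parts,
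\[
\mathfrak q(\sigma)=4\pi\int_0^1\big(\gamma\pb r^4a_r^2+(3\gamma-4)|\pb_r|r^3a^2\big)dr\gtrsim\int_0^1\frac1{r^2\rb}\Big(\int_0^r\sigma\tilde r^2d\tilde r\Big)^2dr .
\]
By density and Fatou's lemma this lower bound holds for all radial $\sigma\in\mathfrak D$.
\end{proof}

\begin{lemma}\label{iso}
$\Lambda$ is an isomorphism from $\cG\cap H^1$ to $\cQ^0/\R$, and from $\cG\cap\cX_\kappa$ to $\cQ_\kappa/\R$ uniformly in $\kappa$. Moreover $\Lambda^{-1}\Lambda=\Pi$ on $H^1$.
\end{lemma}

\begin{proof}
We have $\Lambda\varphi=-(\gamma-1)\hb\dv\varphi-\varphi\cdot\nabla\hb+\mathcal K\sigma_\varphi$. By (\ref{kb}), $\mathcal K$ maps $\mathfrak D$ into $H^1\cap L^\infty$, and $\mathcal K\sigma$ is Lipschitz if $|\sigma|\lesssim k$. So $\Lambda$ is bounded in both settings. If $\zeta\in\cG\cap H^1$ and $\Lambda\zeta$ is constant, then $\sigma_\zeta=0$ by Lemma \ref{coer}, and so $\zeta=0$.

Let $H=\phi+\hb G\in\cQ^0$. By Lemma \ref{coer} there are $\sigma\in\mathfrak D$ and $c\in\R$ with $\sigma/k+\mathcal K\sigma=H+c$. Put $\phi_1=\phi+c-\mathcal K\sigma\in H^1$ and $\varphi=\phi_1y/|\hb_r(1)|$. Then
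\[
\sigma-\sigma_\varphi=\rb G_1,\qquad G_1=\alpha G+\dv\varphi+\frac{\alpha\phi_1}{\hb}\Big(1-\frac{r\hb_r(r)}{\hb_r(1)}\Big)\in L^2,\qquad\int\rb G_1=0 .
\]
Let $G_0(r)$ be the spherical mean of $G_1$, and set
\[
f=-r\nabla_{S^2}\Delta_{S^2}^{-1}(G_1-G_0)+\frac n{r^2\rb}\int_r^1\rb G_0\tilde r^2d\tilde r .
\]
Then $\sigma_f=\rb G_1$ and $|f|_1\lesssim\|G_1\|$. Thus $\zeta=\Pi(\varphi+f)$ has $\sigma_\zeta=\sigma$, and Lemma \ref{proj} gives $|\zeta|_1\lesssim\|H\|_{\cQ^0}$.

For $r\geq\frac12$, the symmetry of $\nabla\zeta$ controls all its entries except $n\cdot\partial_r\zeta$ by $\nabla_\tau\zeta$. For that entry we differentiate (\ref{ray}) with $w=\zeta-\varphi$:
\begin{equation}\label{hardy}
|n\cdot\partial_rw|\lesssim|G_1+\dv w_\tau|+\frac1d\int_r^1|G_1+\dv w_\tau|\,d\tilde r .
\end{equation}
Hardy's inequality bounds this in $L^2$. In the interior we use elliptic regularity for
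\begin{equation}\label{dc}
\mathrm{curl}\,\zeta=0,\qquad\dv\zeta=-\alpha(\phi_1/\hb+G)-\zeta\cdot\nabla\log\rb .
\end{equation}
Hence $\|\zeta\|_{H^1}\lesssim\|H\|_{\cQ^0}$. This proves the first assertion. The last one follows because $\sigma_{\Pi\varphi}=\sigma_\varphi$.

Now let $H\in\cQ_\kappa$. Since $\Lambda^{-1}$ commutes with rotations, $|\zeta|_{1,3}+\kappa|\zeta|_{1,4}\lesssim\|H\|_{\cQ_\kappa}$. As $H$ and $\mathcal K\sigma$ are bounded, $|\sigma|\lesssim k$. So $\phi_1$ is Lipschitz and $G_1$ is bounded. Then (\ref{sob}) and (\ref{hardy}) bound $\nabla\zeta$ in $L^\infty(r\geq\frac12)$. Finally, (\ref{dc}) gives first $\zeta\in W^{1,4}_{\rm loc}$ and then $\chi\zeta\in W^{2,4}\subset W^{1,\infty}$, with the required bounds.
\end{proof}

The gravity terms will be handled by a pointwise inequality. Let $\alpha_1=\min(\alpha,1)$. For $j=1,2$,
\begin{equation}\label{whit}
\rb\hat{\rb}\,|\zeta-\hat\zeta|^j\lesssim|y-\hat y|^{\alpha_1}\Big\{\rb|\zeta|^j+\hat{\rb}|\hat\zeta|^j+\int_0^1(\pb|\nabla\zeta|^j)(y+t(\hat y-y))\,dt\Big\}.
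\end{equation}
Indeed, if $|y-\hat y|>d/2$, then $\rb+\hat{\rb}\lesssim|y-\hat y|^\alpha$. Otherwise the depth is comparable to $d$ along the segment, and $d^{2\alpha}|y-\hat y|\lesssim d^{\alpha+1}|y-\hat y|^{\alpha_1}$.

\begin{lemma}\label{ell}
For $\zeta\in\cG\cap H^1$,
\[
\|L\zeta\|_*\approx|\zeta|_{w,0},\qquad\langle L\zeta,\zeta\rangle\approx\int\pb|\nabla\zeta|^2+\rb|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
The upper bounds follow from (\ref{L2}) and (\ref{whit}). Given $f\in L^2$, write $\Pi f=\nabla\psi$ and let $\varphi=\Lambda^{-1}\psi$. By Lemmas \ref{proj} and \ref{iso}, $\|\varphi\|_{H^1}\lesssim\|f\|$. By (\ref{L1}), $\langle L\zeta,\varphi\rangle=\int\sigma_\zeta\psi=\int\rb\zeta\cdot f$. Hence $\|\rb\zeta\|\lesssim\|L\zeta\|_*$. Since $\nabla\zeta$ is symmetric and $|\nabla\pb|\lesssim\rb$, (\ref{L2}) gives
\[
\|\pb\nabla\zeta\|^2\leq\langle L\zeta,\pb\zeta\rangle+C\|\rb\zeta\|\,|\zeta|_{w,0}\lesssim\|L\zeta\|_*|\zeta|_{w,0}.
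\]
This proves the first equivalence.

Next write $\zeta=\nabla\psi$. By the Hardy and Poincar\'e inequalities we can normalize $\psi$ so that $\int k\psi^2\lesssim\int\rb|\zeta|^2$. Then $\int\rb|\zeta|^2=\int\sigma_\zeta\psi$ and Lemma \ref{coer} give $\int\rb|\zeta|^2\lesssim\langle L\zeta,\zeta\rangle$. In (\ref{L2}) with both arguments equal to $\zeta$, the first term is at least $\int\pb|\nabla\zeta|^2$. Using (\ref{whit}) only where $|y-\hat y|<\delta$, the second is bounded by $C\delta^{\alpha_1}\int\pb|\nabla\zeta|^2+C_\delta\int\rb|\zeta|^2$. Take $\delta$ small.
\end{proof}

\begin{prop}\label{dec}
Let $\eps+\|\eta-\id\|_{\cX_\kappa}\leq\delta$, where $\delta$ is small independently of $\kappa$. There is a unique small $\zeta=\zeta(\eta)\in\cG\cap\cX_\kappa$ such that $Y=\eta-\zeta$ has $\cH(Y)$ constant. It depends smoothly on $\eta$, does not depend on $\kappa$, and satisfies
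\begin{equation}\label{dz}
\|\zeta\|_{\cX_\kappa}\lesssim\delta,\qquad\|\zeta'(\eta)v-\Pi v\|_X\lesssim\delta\|v\|_X\quad\text{for }X=\cX_\kappa\text{ and }X=H^1 .
\end{equation}
Moreover $V'(Y)=0$, $\int\rho_0Y=0$ and $\omega(Y)\mathcal J(Y)=\ell e$.
\end{prop}

\begin{proof}
The map $(\theta,\ell,\xi)\mapsto\cH$ is analytic near $0$ from $\cM_\kappa\times\R\times\cX_\kappa$ to $\cQ_\kappa$, uniformly in $\kappa$ and $e$. For $h(\rho_0/J)=\hb\,(e^\theta/J)^{\gamma-1}$ this holds because $\cM_\kappa$ is an algebra. For $\Psi$ and $\nabla\Psi=F^T\tilde g$, expand $|Q\eta|^{-1}$ and $\Gamma(Q\eta)$ in powers of $Q\xi$, in the algebra on $B\times B$ with norm $\|\cdot\|_{L^\infty}+|\cdot|_3+\kappa|\cdot|_4$. Then use that integration against $|y-\hat y|^{-2}d\hat y$ is bounded on $L^\infty$ and for each $|\cdot|_j$. The same formulas, with one factor in $L^2$ and the others in $L^\infty$, show that $\cH'(Y)-\Lambda$ has norm $O(\delta)$ from $H^1$ to $\cQ^0$ when $\|Y-\id\|_{W^{1,\infty}}\lesssim\delta$.

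Since $|\ell|\lesssim\eps$, Lemma \ref{iso} and the implicit function theorem give $\zeta$ with $\|\zeta\|_{\cX_\kappa}\lesssim\delta$. Uniqueness in $\cX$ shows that $\zeta$ does not depend on $\kappa$. The derivative $\dot\zeta=\zeta'(\eta)v$ satisfies $\cH'(Y)(v-\dot\zeta)=\text{const}$, that is,
\[
\dot\zeta-\Pi v=\Lambda^{-1}(\cH'(Y)-\Lambda)(v-\dot\zeta).
\]
This proves (\ref{dz}).

On $Y(B)$, the enthalpy of $\rho_Y=(\rho_0/J_Y)\circ Y^{-1}$ is a constant minus a $C^1$ potential, and it vanishes on the boundary. So $\nabla p(\rho_Y)=-\rho_Y\,\tilde g(Y)\circ Y^{-1}$, and integration by parts gives $V'(Y)=0$. Testing with constants gives $(\int\rho_0)c+\omega^2e\times(e\times c)=0$ for $c=\int\rho_0Y$. Hence $c=0$, as $\omega$ is small. Testing with $a\times Y$ gives $\omega^2e\times\mathcal J(Y)=0$. Together with $\omega\,e\cdot\mathcal J=\ell$, this is the last claim.
\end{proof}

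\section{Energy Estimates in Lagrangian Coordinates}\label{s3}

Write $\eta(t)=Y(t)+\zeta(t)$ as in Proposition \ref{dec}, and set
\[
D_j=|v|_{1,j}+|\zeta|_{w,j},\qquad K=\|v\|_{\cX}+\|\pb\nabla\zeta\|_{L^\infty}+\|\rb\zeta\|_{L^\infty}.
\]
For functions of time let
\[
[f]_b^2=\int_0^T(1+t)^bf^2dt,\qquad[\![f]\!]^2=\sup_{i\geq0}\int_{I_i}(1+t)f^2dt,
\]
where $I_i=\{t\in[0,T]:2^i\leq1+t<2^{i+1}\}$. The second norm allows decay like $1/t$, and $[f]_b\lesssim_b[\![f]\!]$ for $b<1$. Our a priori assumption is that
\begin{equation}\label{N}
\cN=\eps+\sup_{0\leq t\leq T}\|\xi\|_{\cX}+[\![K]\!]
\end{equation}
is smaller than a fixed small constant. By Korn's inequality, the rotation invariant operator
\[
\langle\tA v,\varphi\rangle=\langle\sA v,\varphi\rangle+\int\rb v\cdot\int\rb\varphi+\int\rb\,y\times v\cdot\int\rb\,y\times\varphi
\]
is coercive on $H^1$.

\begin{lemma}\label{nonlin}
Let $X=\cN+|\xi|_{1,4}$. Then $|\zeta(0)|_{1,4}\lesssim\eps$, and
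\begin{align}
\|\zeta_t-\Pi v\|_{H^1}+\|V'(\eta)-L\zeta\|_*+\|\sA_\eta v-\tA v\|_*+\|\cC\|&\lesssim\cN D_0,\label{n0}\\
|\zeta_t-\Pi v|_{1,4}+|V'(\eta)-L\zeta|_{*,4}+|\sA_\eta v-\tA v|_{*,4}+|\cC|_4&\lesssim\cN D_4+XK.\label{n4}
\end{align}
\end{lemma}

\begin{proof}
The first claim is (\ref{dz}) with $\kappa=1$. At a given time take $\kappa=\cN/X$, so that $\|\xi\|_{\cX_\kappa}+\|\zeta\|_{\cX_\kappa}\lesssim\cN$. The bounds on $\zeta_t$ follow from (\ref{dz}), after division by $\kappa$ in the case of (\ref{n4}).

Write $V'(\eta)-L\zeta=\int_0^1(V''(Y+a\zeta)-L)\zeta\,da$. Paired with $\varphi$, its pressure part, its gravity part, and $(\sA_\eta-\sA)v$ have the forms
\[
\int m\,[\pb\nabla\zeta]:\nabla\varphi,\qquad\int m\,[\rb\hat{\rb}(\zeta-\hat\zeta)]\cdot Q\varphi\,d\pi,\qquad\int m\,[\nabla v]:\nabla\varphi .
\]
In each case the coefficient obeys $\|m\|_{L^\infty}+\kappa|m|_4\lesssim\cN$, so $|m|_4\lesssim X$. Each bracket is $O(K)$ in $L^\infty$ and $O(D_j)$ in $|\cdot|_j$. Now apply (\ref{moser}).

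The remaining parts of $V'(\eta)-L\zeta$, and also $\cC$, are $O(\eps D_j)$ in $|\cdot|_j$, because $|\omega|\lesssim\eps$, $|\omega_t|\lesssim\eps\|v\|$ and $|\eta|_4+|Y|_4\lesssim1$. Finally, (\ref{mom}) and Proposition \ref{dec} give
\[
\int\rho_0\,\eta\times v=\omega(Y)\mathcal J(Y)-\omega(\eta)\mathcal J(\eta)=O(\eps\|\rb\zeta\|).
\]
Hence $|\int\rb v|+|\int\rb\,y\times v|\lesssim\cN D_0$, which bounds $(\tA-\sA)v$.
\end{proof}

We first derive the decay of the energy. Let $b_*=2-\frac1\gamma$, and note that $b_*>\frac54$.

\begin{lemma}\label{low}
$V(Y(t))$ is constant in time, and $\cE_0=\frac12\int\rho_0|v|^2+V(\eta)-V(Y)$ satisfies
\begin{equation}\label{E0}
\cE_0\approx\int\rb|v|^2+\pb|\nabla\zeta|^2+\rb|\zeta|^2,\qquad\cE_0\lesssim\cN^2(1+t)^{-b_*}.
\end{equation}
Moreover $[D_0]_b\lesssim_b\cN$ for $b<b_*$.
\end{lemma}

\begin{proof}
The first claim holds because $V'(Y)=0$. By Taylor's formula at $Y$ and (\ref{whit}),
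\[
\big|V(\eta)-V(Y)-\tfrac12\langle L\zeta,\zeta\rangle\big|\lesssim\cN\int\pb|\nabla\zeta|^2+\rb|\zeta|^2 .
\]
So Lemma \ref{ell} gives the equivalence in (\ref{E0}). By (\ref{mom}), $\int\rho_0\cC\cdot v=0$. Hence, by (\ref{eq}) and (\ref{n0}),
\begin{align*}
\frac d{dt}\cE_0&=-\langle\sA_\eta v,v\rangle\leq-c\|v\|_{H^1}^2+C\cN D_0^2,\\
\frac d{dt}\int\rho_0v\cdot\tA^{-1}L\zeta&\leq-c\|L\zeta\|_*^2+C\|v\|_{H^1}^2+C\cN D_0^2 .
\end{align*}
Since $\|L\zeta\|_*^2\lesssim\langle L\zeta,\zeta\rangle$, adding a small multiple of the last integral to $\cE_0$ produces $\cE\approx\cE_0$ with
\begin{equation}\label{Ed}
\cE'+cD_0^2\leq0,\qquad\cE(0)\lesssim\eps^2 .
\end{equation}

For $0<a\leq1$ we have $\int_{\{\pb<a\}}\pb\lesssim a^{b_*}$ and $\int_{\{\rb<a\}}\rb\lesssim a^\gamma\leq a^{b_*}$. Using $\|\zeta\|_{W^{1,\infty}}\lesssim\cN$ on these sets, we obtain
\[
\cE\lesssim\cN^2a^{b_*}+a^{-1}D_0^2 .
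\]
Choose $a$ to be a small multiple of $(\cE/\cN^2)^{1/b_*}$. Then (\ref{Ed}) gives $(\cE/\cN^2)'\leq-c(\cE/\cN^2)^{1+1/b_*}$, which proves (\ref{E0}). The last claim follows from $\int_t^TD_0^2\lesssim\cE(t)$ by summing over the intervals $I_i$.
\end{proof}

At the highest order we use a weaker time weight, for which a linear estimate is available.

\begin{lemma}\label{lin}
Let $0<\delta<1$. If $\rb v_t+\tA v+L\zeta=f_1$ and $\zeta_t=\Pi v+f_2$, then, with $\mathcal R=\|f_1\|_*+\|f_2\|_{H^1}$,
\[
\big[\|v\|_{H^1}+\|L\zeta\|_*\big]_{1-\delta}\lesssim_\delta\|v(0)\|+\|\zeta(0)\|_{H^1}+[\mathcal R]_{1-\delta}.
\]
\end{lemma}

\begin{proof}
Recall that $L\Pi=L$. For a small $c_0>0$, the functional
\[
E_1=\tfrac12\|\sqrt{\rb}v\|^2+\tfrac12\langle L\zeta,\zeta\rangle+c_0\int\rb v\cdot\tA^{-1}L\zeta
\]
satisfies $0\leq E_1\leq\|\sqrt{\rb}v\|^2+\langle L\zeta,\zeta\rangle$ and $E_1'+c(\|v\|_{H^1}^2+\|L\zeta\|_*^2)\leq C\mathcal R^2$.

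Let $w=\zeta(0)+\int_0^t(v+f_2)$, so that $Lw=L\zeta$, and let $E_2=\frac12\langle\tA w,w\rangle+\int\rb v\cdot w$. Then $E_2\geq c\|w\|_{H^1}^2-C\|\sqrt{\rb}v\|^2$, and
\begin{align*}
E_2'&=-\langle L\zeta,\zeta\rangle+\langle f_1+\tA f_2,w\rangle+\int\rb v\cdot(v+f_2)\\
&\leq-\langle L\zeta,\zeta\rangle+C(\mathcal R\|w\|_{H^1}+\|v\|^2+\mathcal R^2).
\end{align*}
With $\tau=t_*+t$, differentiate $\tau^{1-\delta}E_1+\tau^{-\delta}E_2$. The terms containing $\langle L\zeta,\zeta\rangle$ have a nonpositive sum. The derivative of $\tau^{-\delta}$ contributes $-c\delta\tau^{-1-\delta}\|w\|_{H^1}^2$. This absorbs $C\tau^{-\delta}\mathcal R\|w\|_{H^1}$ at the cost of $C_\delta\tau^{1-\delta}\mathcal R^2$. If $t_*$ is large, the terms $C\tau^{-\delta}\|v\|^2$ are absorbed by $c\tau^{1-\delta}\|v\|_{H^1}^2$, and the functional is nonnegative. Integrate in time.
\end{proof}

\begin{lemma}\label{high}
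$\big[D_4+|\rb v_t|_{*,4}\big]_{24/25}\lesssim\eps+\cN^2$.
\end{lemma}

\begin{proof}
Multiply (\ref{eq}) by $e^{-\theta}$. Functions in $W^{1,4}$ are multipliers of $H^1$, so $e^{-\theta}-1$ has operator norm $O(\eps)$ for $|\cdot|_{*,4}$. By (\ref{n4}), the pair $(v,\zeta)$ solves the system of Lemma \ref{lin} with $|f_1|_{*,4}+|f_2|_{1,4}\lesssim\cN D_4+XK$. The operators $Z^I$ commute with that system. With $\delta=\frac1{25}$, Lemmas \ref{lin} and \ref{ell} give
\[
[D_4]_{1-\delta}\lesssim\eps+\cN[D_4]_{1-\delta}+[XK]_{1-\delta}.
\]
Let $a_i^2=\int_{I_i}(1+t)^{1-\delta}D_4^2$. On $I_j$ we have $X\lesssim\cN+\int_0^tD_4\lesssim\cN+\sum_{i\leq j}2^{i\delta/2}a_i$. By Young's inequality for sequences,
\[
[XK]_{1-\delta}^2\lesssim[\![K]\!]^2\sum_j2^{-j\delta}\Big(\cN+\sum_{i\leq j}2^{i\delta/2}a_i\Big)^2\lesssim\cN^2\big(\cN^2+[D_4]_{1-\delta}^2\big).
\]
Since $[D_4]_{1-\delta}$ is finite by (\ref{reg}), it can be absorbed. The equation then bounds $\rb v_t$.
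\end{proof}

\begin{lemma}\label{vt}
For $0\leq b\leq2$, $\ \sup_t(1+t)^{b/2}\|v\|_{H^1}+\big[\|v_t\|_{H^1}\big]_b\lesssim\eps+[D_0]_b$.
\end{lemma}

\begin{proof}
Differentiating (\ref{eq}) in time,
\[
(\rho_0v_t)_t+\sA_\eta v_t=-(\partial_t\sA_\eta)v-V''(\eta)v-\rho_0\cC_t .
\]
The right side is $O((1+K)\|v\|_{H^1}+\eps\|v_t\|)$ in $(H^1)^*$, so by (\ref{reg}) we may test with $v_t$. By (\ref{eq}) and (\ref{n0}),
\[
\|\sqrt{\rho_0}v_t\|^2\leq\|\rho_0v_t\|_*\|v_t\|_{H^1}\lesssim D_0\|v_t\|_{H^1}.
\]
This controls the lower order term in Korn's inequality and the derivative of the weight. Thus
\[
\frac d{dt}\big\{(1+t)^b\|\sqrt{\rho_0}v_t\|^2\big\}+c(1+t)^b\|v_t\|_{H^1}^2\leq C(1+t)^b\big(D_0^2+K^2\|v\|_{H^1}^2\big).
\]
Also $\sup_t(1+t)^b\|v\|_{H^1}^2\lesssim\eps^2+[D_0]_b^2+[\|v_t\|_{H^1}]_b^2$. Since $\int_0^TK^2\lesssim\cN^2$ is small, the lemma follows.
\end{proof}

Interpolation between these estimates gives integrable decay. The following notion keeps track of it.

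\begin{definition}
A function $f(t)\geq0$ is \emph{fast} if $[f]_b\lesssim\cN^{1-a}(\eps+\cN^2)^a$ for some $b>1$ and $0<a\leq1$ depending only on $\gamma$.
\end{definition}

Since $\eps+\cN^2\lesssim\cN$, sums of fast functions are fast. The function $\eps e^{-ct}$ is fast. If $f$ is fast, so is $\int_0^te^{-c(t-t')}f(t')dt'$. So is $f^aK^{1-a}$ for $0<a\leq1$, by H\"older's inequality and the bound $[K]_b\lesssim_b\cN$ for $b<1$. From now on $\mathsf f$ denotes a fast function, which may be enlarged finitely many times.

\begin{lemma}\label{fast}
The following are fast: $D_3$, $\|v_t\|_{H^1}$, $|\sqrt{\rb}v_t|_2$, $\|v\|_{W^{1,4}}$, $\|\partial_t\tilde g(\eta)\|_{L^\infty}$, the norms of $\pb\nabla\zeta$ and $\rb\zeta$ in $L^m$ for each fixed $2\leq m<\infty$, and the norms $\|\cdot\|_{L^4}$ and $\|\cdot\|_\sharp$ of $\rb(\tilde g(\eta)-\tilde g(Y))$.
\end{lemma}

\begin{proof}
We have $[D_0]_{6/5}\lesssim\cN$ and $D_3\lesssim D_0^{1/4}D_4^{3/4}$. So $D_3$ is fast with $b=\frac14\cdot\frac65+\frac34\cdot\frac{24}{25}=\frac{51}{50}$. By Lemma \ref{vt}, $\|v_t\|_{H^1}$ is fast and $[\|v_t\|_{H^1}]_{6/5}\lesssim\cN$. Integrating the $Z$'s by parts,
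\[
|\sqrt{\rb}v_t|_2^2\lesssim|\rb v_t|_{*,4}\|v_t\|_{H^1},
\]
and $\frac12(\frac{24}{25}+\frac65)>1$. The $W^{1,4}$ and $L^m$ norms interpolate between $D_0$ and $K$. Also $\|\partial_t\tilde g\|_{L^\infty}\lesssim\|v\|_{C^{1/4}}\lesssim\|v\|_{W^{1,4}}$.

Finally let $U=\rb|\zeta|$. By (\ref{whit}), $\rb\hat{\rb}|\zeta-\hat\zeta|\lesssim\min\{K|y-\hat y|^{\alpha_1},U+\hat U\}$. Taking the geometric mean, we get for a large fixed $m$
\[
\rb|g(\eta)-g(Y)|\lesssim\int\frac{\rb\hat{\rb}|\zeta-\hat\zeta|}{|y-\hat y|^3}d\hat y\lesssim K^{1/2}\big(U^{1/2}+\|U\|_{L^m}^{1/2}\big).
\]
Moreover $\|U^{1/2}\|_{L^4}+\|U^{1/2}\|_\sharp\lesssim D_2^{1/2}$. The other terms of $\tilde g$ contribute $O(U+\|U\|)$.
\end{proof}

\section{Boundary Estimates}\label{s4}

We next recover the normal derivatives in the region $r\geq\frac12$. To do so we compare the pressure with the weight of the gas above.

\begin{lemma}\label{bdry}
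On $\{r\geq\frac12\}$ there is a function $m$ with $|m(0)-1|\lesssim\eps$ and $|m_t|\lesssim\mathsf f$, such that $z=\log J+\gamma^{-1}\log m$ satisfies
\begin{gather}
|\nabla v|+\pb|\nabla\zeta|\lesssim\pb|z|+\mathsf f,\label{b1}\\
|z(t,y)|\lesssim\eps e^{-c\pb t}+\int_0^te^{-c\pb(t-t')}\mathsf f(t')\,dt'.\label{b2}
\end{gather}
\end{lemma}

\begin{proof}
For a matrix field $M$ write $\dv M=r^{-2}\partial_r(r^2Mn)+\dv_\tau M$. Here $|\dv_\tau M|\lesssim|M|+|ZM|$. Let $\mathcal Tf=r^{-2}\int_r^1f\,\tilde r^2d\tilde r$ along rays. Then
\begin{equation}\label{T}
|\mathcal Tf|\lesssim\|f\|_\sharp,\qquad|\mathcal T(\pb f)|\lesssim\pb\|f\|_\sharp,\qquad|\mathcal T(\rb f)|\lesssim\pb\|f\|_{L^\infty}.
\end{equation}
The vector $N=(\cof F)n$ is quadratic in $\nabla_\tau\eta$, and $J=N\cdot\partial_r\eta$. Define $W(\eta)$ by
\[
p_0W(\eta)=\mathcal T\big(\dv_\tau P(\eta)+\rho_0\tilde g(\eta)\big).
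\]
Integrate (\ref{eq}) from the boundary, where $(\Sigma-P)n=0$:
\[
\Sigma n=p_0\big(J^{-\gamma}N-W(\eta)\big)+\mathcal T\big(\dv_\tau\Sigma-\rho_0(v_t+\cC)\big).
\]
We have $|\dv_\tau\Sigma|\lesssim|Z\nabla v|+(1+|Z\nabla\xi|)|\nabla v|$, so $\|\dv_\tau\Sigma\|_\sharp\lesssim D_3$ by (\ref{sob}). By Lemma \ref{fast},
\begin{equation}\label{Sn}
\Sigma n=p_0\big(J^{-\gamma}N-W(\eta)\big)+O(\mathsf f).
\end{equation}
The same product estimate gives
\[
\|\pb^{-1}\dv_\tau P_t\|_\sharp+\|\dv_\tau(P(\eta)-P(Y))\|_\sharp\lesssim D_3 .
\]
Hence (\ref{T}), (\ref{sob}) and Lemma \ref{fast} yield
\begin{equation}\label{W}
|\partial_tW(\eta)|+|N_t|+\pb|W(\eta)-W(Y)|+\pb|N-N_Y|\lesssim\mathsf f .
\end{equation}

Integrating $V'(Y)=0$ from the boundary gives $W(Y)=J_Y^{-\gamma}N_Y$. Likewise $W=n$ for the Lane-Emden star, so $|W(\eta(0))-n|\lesssim\eps$ by (\ref{T}). Put $m=W(\eta)\cdot N/|N|^2$. It has the stated properties, and so $|m-1|+|z|\lesssim\cN$. By (\ref{W}), $\pb\,W(\eta)=\pb J_Y^{-\gamma}N+O(\mathsf f)$. Consequently
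\begin{equation}\label{mJ}
\pb|m-J_Y^{-\gamma}|\lesssim\mathsf f,\qquad\Sigma n=p_0(J^{-\gamma}-m)N+O(\mathsf f).
\end{equation}

On the other hand, $|\nabla_\tau v|\lesssim\mathsf f$ by (\ref{sob}), so the definition of $\Sigma$ gives
\[
\Sigma n=J^{-1}\big(\mu|N|^2\partial_rv+(\mu+\lambda)(N\cdot\partial_rv)N\big)+O(\mathsf f).
\]
We solve for $\partial_rv$ and use $J^{-\gamma}-m=m(e^{-\gamma z}-1)$:
\[
\partial_rv=\frac{Jp_0m(e^{-\gamma z}-1)}{\nu|N|^2}\,N+O(\mathsf f).
\]
Since $J_t=N\cdot\partial_rv+O(\mathsf f)$, it follows that
\[
z_t=\nu^{-1}p_0m\,(e^{-\gamma z}-1)+O(\mathsf f).
\]
The first term on the right equals $-a\pb z$ with $a=a(t,y)\approx1$. This proves (\ref{b2}), and we have also obtained the bound on $\nabla v$ in (\ref{b1}).

For $\zeta$, (\ref{sob}) gives $\pb|\nabla_\tau\zeta|\lesssim D_3$. By the symmetry of $\nabla\zeta$, the tangential part of $\pb\,\partial_r\zeta$ obeys the same bound. Finally
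\[
N\cdot\partial_r\zeta=J-J_Y-(N-N_Y)\cdot\partial_rY,
\]
and $\pb|J-J_Y|\lesssim\pb|z|+\mathsf f$ by (\ref{mJ}). As $N$ is close to $n$, this completes (\ref{b1}).
\end{proof}

\section{Interior Estimates}\label{s5}

The fields $Z$ degenerate at the center. There the pressure is bounded below, and it damps the density gradient exponentially.

\begin{lemma}\label{int}
$\|\chi v\|_{W^{2,4}}$ is fast, and $\|\chi\zeta\|_{W^{2,4}}\lesssim\mathsf f+\cN K$.
\end{lemma}

\begin{proof}
Let $U=\|\chi v\|_{W^{2,4}}$, $H=\cH(\eta)-\cH(Y)$ and $G=\chi\nabla H=\chi\nabla\cH(\eta)$. On $\frac12\leq r\leq\frac34$ we have $\pb\gtrsim1$, so Lemma \ref{bdry} gives $|\nabla v|\lesssim\mathsf f$ there. Hence $|\nabla v|\lesssim U+\mathsf f$ for $r\leq\frac34$. In the same ball $|H|\lesssim|\nabla\zeta|+|\zeta|+\|\rb\zeta\|_{L^4}$, so $\|H\|_{L^4(r\leq3/4)}$ is fast. Also $\|\chi\nabla^2\eta\|_{L^4}\lesssim\cN$.

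By (\ref{eq}), (\ref{VH}) and Lemma \ref{fast}, we therefore have on $\R^3$
\[
-\mu\Delta(\chi v)-(\mu+\lambda)\nabla\dv(\chi v)+\nabla(\chi\rb H)=\mathcal R,\qquad\|\mathcal R\|_{L^4}\lesssim\mathsf f+\cN(U+\|G\|_{L^4}).
\]
The Calder\'on-Zygmund inequality gives $U\lesssim\mathsf f+\|G\|_{L^4}$. The gradient part of the equation is $\nabla(\chi\rb H-\nu\dv(\chi v))=\nabla\Delta^{-1}\dv\mathcal R$, so
\[
\|\nu\chi\nabla\dv v-\rb G\|_{L^4}\lesssim\mathsf f+\cN\|G\|_{L^4}.
\]
From the definition of $\cH$,
\begin{align*}
G_t&=-(\gamma-1)\chi\nabla\big(h(\rho_0)J^{-\gamma}\cof F:\nabla v\big)+\chi\,\partial_t(F^T\tilde g)\\
&=-(\gamma-1)\hb\,\chi\nabla\dv v+O_{L^4}(\mathsf f+\cN U).
\end{align*}
Since $(\gamma-1)\hb\rb=\gamma\pb$, we arrive at
\[
G_t+\frac{\gamma\pb}\nu G=O_{L^4}(\mathsf f+\cN\|G\|_{L^4}),\qquad\|G(0)\|_{L^4}\lesssim\eps .
\]
As $\pb\gtrsim1$ on the support of $G$, it follows that $\|G\|_{L^4}$ is fast, and hence so is $U$.

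Next, we can write
\[
H=-(\gamma-1)\hb\,(\dv\zeta+M:\nabla\zeta)+\Psi(\eta)-\Psi(Y),\qquad\|M\|_{\cM_0}\lesssim\cN .
\]
The gradient of $\Psi(\eta)-\Psi(Y)$ is $\nabla\zeta^T\tilde g(\eta)+\nabla Y^T(\tilde g(\eta)-\tilde g(Y))$. By Lemma \ref{fast} its norm in $L^4(r\leq\frac34)$ is fast. Therefore
\[
\|\chi\nabla\dv\zeta\|_{L^4}\lesssim\mathsf f+\cN(\|\chi\zeta\|_{W^{2,4}}+K).
\]
Since $\Delta\zeta=\nabla\dv\zeta$, the Calder\'on-Zygmund inequality gives the second claim.
\end{proof}

\section{Closing the Estimates}\label{s6}

\begin{prop}\label{close}
If $\eps$ is small enough, then $\cN\lesssim\eps$ for every $T$ for which (\ref{reg}) holds.
\end{prop}

\begin{proof}
Suppose first that $\cN$ is small. Integration along rays gives
\[
\|\rb\zeta\|_{L^\infty}\lesssim\|\pb\nabla\zeta\|_{L^\infty}+D_0 .
\]
So Lemmas \ref{fast}, \ref{bdry} and \ref{int} yield $K\lesssim\mathsf f+\sup_{r\geq1/2}\pb|z|$.

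Let $a,b$ be the exponents of $\mathsf f$, and put $\cN_1=\cN^{1-a}(\eps+\cN^2)^a$. Then $\eps+\|\mathsf f\|_{L^1}+[\mathsf f]_b\lesssim\cN_1$. Splitting the integral in (\ref{b2}) at $t/2$, we find
\[
\sup_{r\geq1/2}\pb|z|\lesssim\frac{\cN_1}{1+t}+(1+t)^{-b/2}\,\mathfrak M\big((1+\cdot)^{b/2}\mathsf f\big)(t),
\]
where $\mathfrak M$ is the Hardy-Littlewood maximal operator. It is bounded on $L^2$, so $[\![K]\!]\lesssim\cN_1$.

This bound on $K$ is not integrable in time. However, for each fixed $y$, (\ref{b2}) gives
\[
\int_0^T\pb\,|z(t,y)|\,dt\lesssim\eps+\|\mathsf f\|_{L^1}\lesssim\cN_1 .
\]
By (\ref{b1}), $|\nabla\xi|\lesssim\cN_1$ for $r\geq\frac12$. All other parts of $\|v\|_{\cX}$ are fast, and hence $\sup_t\|\xi\|_{\cX}\lesssim\cN_1$.

We have shown $\cN\lesssim\cN^{1-a}(\eps+\cN^2)^a$, that is, $\cN\lesssim\eps+\cN^2$. The quantity (\ref{N}) is continuous in $T$ and is $O(\eps)$ at $T=0$. A continuity argument finishes the proof.
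\end{proof}

\section{Local in time Strong Solutions}\label{s7}

We return to (\ref{L}) in the original frame, under the hypotheses of Theorem \ref{local}. Call the given data $(\rho_*,\eta_*,v_*)$, and let $\sA_*=\sA_{\eta_*}$ and $T\leq1$. In this section constants may depend on these data, but not on $T$.

Let $\mathcal W\subset(H^1)^*$ be the space of functionals $\varphi\mapsto\int f\cdot\varphi+G:\nabla\varphi$ with $f\in L^q$ and $G\in W^{1,q}$, with the quotient norm. We use two standard facts:
\begin{equation}\label{korn}
\|v\|_{H^1}^2\lesssim\langle\sA_*v,v\rangle+\|\sqrt{\rho_*}v\|^2,\qquad\|v\|_{W^{2,q}}\lesssim\|\sA_*v\|_{\mathcal W}+\|v\|_{H^1}\qquad(v\in H^1).
\end{equation}
The first is Korn's inequality on $\eta_*(\Omega)$; note that a nonzero rigid motion cannot vanish on $\{\rho_*>0\}$. The second is $W^{2,q}$ regularity for the traction problem \cite{ADN}, which extends to coefficients in $W^{1,q}$, $q>3$, by freezing them. Define
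\[
\|f\|_{\mathbb F_T}=\|t^{-s/2}(f,tf_t)\|_{L^2(0,T;(H^1)^*)}+\|t^{\beta/2}f\|_{L^2(0,T;\mathcal W)}.
\]

\begin{lemma}\label{para}
For $v_0\in H^s$ and $f\in\mathbb F_T$, the problem $\rho_*v_t+\sA_*v=f$, $\sqrt{\rho_*}v|_{t=0}=\sqrt{\rho_*}v_0$ has a unique solution in $\mathbb E_T$, and
\[
\|v\|_{\mathbb E_T}\lesssim\mathsf n_T(v_0)+\|f\|_{\mathbb F_T}.
\]
Here $\mathsf n_T$ is a seminorm with $\mathsf n_T(v_0)\lesssim\|v_0\|_{H^s}$ and $\mathsf n_T(v_0)\to0$ as $T\to0$.
\end{lemma}

\begin{proof}
Extend $v_0$ to $\R^3$ by a bounded linear operator, and let $v^\circ=e^{t\Delta}v_0$. By Plancherel's theorem and $0<s<1$,
\[
\mathsf n_T(v_0)=\|t^{-s/2}(v^\circ,tv^\circ_t)\|_{L^2H^1}+\|t^{(1-s)/2}(v^\circ_t,tv^\circ_{tt})\|_{L^2L^2}
\]
has the stated properties. The difference $w=v-v^\circ$ must solve
\[
\rho_*w_t+\sA_*w=\rho_*f_1+f_2,\qquad f_1=-v^\circ_t,\quad f_2=f-\sA_*v^\circ,
\]
with zero data.

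First replace $\rho_*$ by $\rho_*+\delta$, and take $f_1,f_2$ smooth in time and zero near $t=0$. Such functions are dense for the norms used below, which are weighted $H^1$ norms in the variable $\log t$. The solution then exists, is smooth in time, and vanishes near $t=0$. Test with $t^{-s}w$. The derivative of the weight has a favorable sign, and (\ref{korn}) gives
\[
\sup_tt^{-s}\|\sqrt{\rho_*}w\|^2+\int_0^T\big(t^{-1-s}\|\sqrt{\rho_*}w\|^2+t^{-s}\|w\|_{H^1}^2\big)dt\lesssim\int_0^T\big(t^{1-s}\|f_1\|^2+t^{-s}\|f_2\|_*^2\big)dt .
\]
The function $tw_t$ solves the same equation with sources $(tf_1)_t$ and $(tf_2)_t-\sA_*w$, so the same estimate applies to it. These bounds are uniform in the approximation. Passing to weak limits, we obtain a solution for which
\[
\|t^{-s/2}(v,tv_t)\|_{L^2H^1}+\|t^{(1-s)/2}\sqrt{\rho_*}v_t\|_{L^2L^2}\lesssim\mathsf n_T(v_0)+\|f\|_{\mathbb F_T}.
\]
Now $\|\rho_*v_t\|_{L^q}\lesssim\|\sqrt{\rho_*}v_t\|^{1-\vartheta}\|v_t\|_{H^1}^\vartheta$, and $(1-\vartheta)(1-s)+\vartheta(2-s)=\beta$. So (\ref{korn}) bounds $t^{\beta/2}v$ in $L^2W^{2,q}$. Uniqueness follows from the energy identity on $[t',t]$ as $t'\to0$.
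\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\rho_0=e^\theta\rho_*$, and let $(\theta,\eta_0,v_0)$ be within $\delta$ of $(0,\eta_*,v_*)$. With $\eta=\eta_0+\int_0^tv$, problem (\ref{L}) becomes
\[
\rho_*v_t+\sA_*v=f(v):=(\sA_*-e^{-\theta}\sA_\eta)v-e^{-\theta}\mathsf F(\eta).
\]
By the Cauchy-Schwarz inequality and the Sobolev inequality in $\log t$,
\[
\|v\|_{L^1W^{2,q}}\lesssim T^{(1-\beta)/2}\|v\|_{\mathbb E_T},\qquad\sup_tt^{(1-s)/2}\|v\|_{H^1}\lesssim\|v\|_{\mathbb E_T}.
\]
Consequently
\begin{equation}\label{bil}
\big\|t^{1-s/2}\|v\|_{W^{2,q}}(1+\|w\|_{H^1})\big\|_{L^2(0,T)}\lesssim T^{(1-\beta)/2}\|v\|_{\mathbb E_T}(1+\|w\|_{\mathbb E_T}).
\end{equation}

Admissible maps are bi-Lipschitz and form an open subset of $W^{2,q}$. Since $W^{1,q}$ is an algebra that multiplies $H^1$ and $\mathcal W$, the operator $e^{-\theta}\sA_\eta$ depends smoothly on $(\theta,\eta)$, both as a map $H^1\to(H^1)^*$ and as a map $W^{2,q}\to\mathcal W$. The same is true of $e^{-\theta}\mathsf F(\eta)\in\mathcal W$. For the gravity this holds because $Q\eta\in L^\infty$ stays away from zero, so that $\eta\mapsto g(\eta)\in L^\infty$ is smooth.

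Hence, for small $\delta$ and $T$, $f$ is a smooth map of $(\theta,\eta_0,v)$ into $\mathbb F_T$ for $\|v\|_{\mathbb E_T}<2$, and
\[
\|f(v)\|_{\mathbb F_T}+\|f'(v)\|_{\mathbb E_T\to\mathbb F_T}\lesssim\delta+T^{(1-\beta)/2}+T^{(1-s)/2}.
\]
Indeed, $\sA_*-e^{-\theta}\sA_\eta$ has norm $O(\delta+T^{(1-\beta)/2})$. The force is bounded in $\mathcal W$ and contributes $T^{(1-s)/2}$. The terms in which $t\partial_t$ falls on $\eta$ are bounded by (\ref{bil}).

By Lemma \ref{para}, solving the linear problem with source $f(v)$ is a contraction of the closed unit ball of $\mathbb E_T$ when $\delta$ and $T$ are small. The uniform contraction principle gives a solution that depends smoothly on the data. Any strong solution lies in the unit ball of $\mathbb E_{T'}$ for small $T'$, so it agrees with this one near $t=0$. Repeating this argument at positive times, where $v\in C_tH^1$, gives uniqueness on the whole interval.
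\end{proof}

\section{Global in time Strong Solutions}\label{s8}

We first identify the equilibria of Proposition \ref{dec}.

\begin{lemma}\label{uniq}
Let $\gamma>\frac43$, let $\|\theta\|_{L^\infty}+|\ell|+\|Y-\id\|_{W^{1,\infty}}$ be small, and let $\cH(Y)$ be constant. Then $\rho_Y=(\rho_0/J_Y)\circ Y^{-1}$ depends only on its mass and on $\ell e$. It is axisymmetric, and it is a Lane-Emden star if $\ell=0$.
\end{lemma}

\begin{proof}
As in Proposition \ref{dec}, $\rho_Y$ has center of mass zero. Thus $h(\rho_Y)=U$ on $Y(B)$, where $U=c+|x|^{-1}*\rho_Y+\frac12\omega^2|e\times x|^2$. On $\{|x|\leq2\}$, $U$ is $C^1$-close to the corresponding function for $\rb$, whose radial derivative is negative for $\frac12\leq r\leq2$. Since $U$ vanishes on $\partial Y(B)$, we get $\rho_Y=h^{-1}(U_+)$ on all of $\{|x|\leq2\}$.

Suppose that the first claim fails. Then there is a sequence of pairs $\rho_1\neq\rho_2$ with equal masses and equal $\ell e$, along which the small quantity tends to zero. Normalize $U_1-U_2$ to a function $w$ with $\sup_{|x|\leq2}|w|=1$, and let $\sigma$ be $\rho_1-\rho_2$ with the same normalization. Then
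\[
\sigma=\tilde kw,\qquad w=\text{const}+|x|^{-1}*\sigma+o(1)\|\sigma\|_{L^1},
\]
where $\tilde k$ is a constant times $\int_0^1(aU_1+(1-a)U_2)_+^{\alpha-1}da$, the integrand being zero where the bracket is nonpositive.

Each $aU_1+(1-a)U_2$ is positive exactly on a $C^1$-small perturbation of $B$, and is comparable there to the distance to the boundary. So $\tilde k$ is bounded in some $L^m$ with $m>1$, it tends to $k$ in $L^1$, and it obeys the second bound in (\ref{kb}) uniformly. Therefore $|x|^{-1}*\sigma$ is uniformly Lipschitz, and $w$ converges uniformly along a subsequence. In the limit $\sigma=kw\in\mathfrak D$, $\int x\sigma=0$, and $\sigma/k+\mathcal K\sigma$ is constant on $B$. Lemma \ref{coer} gives $\sigma=0$. Then $w$ is constant and vanishes on $B$, a contradiction.

Rotating $(\theta,Y)$ about $e$ now shows that $\rho_Y$ is axisymmetric. Since $\gamma\neq\frac43$, the Lane-Emden stars of all nearby masses arise from constant $\theta$ and dilations $Y$. This proves the last claim.
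\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
\emph{Step 1: regularity.} Let $[0,T^*)$ be the maximal interval of existence. Apply Theorem \ref{local} at the steady datum $(\theta,\eta_0,v_0)=(0,\id,0)$. It gives a fixed time $T_0\leq1$ and a smooth solution map into $\mathbb E_{T_0}$, which commutes with rotations by uniqueness. By (\ref{eps}), the orbit of our datum is a $C^4$ function on $SO(3)$, at $C^4$-distance $O(\eps)$ from the steady datum. The chain rule gives $\|Z^Iv\|_{\mathbb E_{T_0}}\lesssim\eps$ for $|I|\leq4$.

Hence $\|\eta-\id\|_{W^{2,4}}\lesssim\eps$ on $[0,T_0]$. Also, at some $t_0\in(T_0/2,T_0)$, both the norm (\ref{eps}) of the solution and $\|v_t(t_0)\|_{H^1}$ are $O(\eps)$.

For $T<T^*$, the trajectory on $[t_0,T]$ is compact in $W^{2,4}\times H^1$. So it is covered by finitely many overlapping local solution maps, and the chain rule gives the regularity (\ref{reg}) on $[t_0,T]$. We move the time origin to $t_0$ and use the rotating frame of Section \ref{s2}. Proposition \ref{close} gives $\cN\lesssim\eps$ for all $T<T^*$.

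\emph{Step 2: global existence.} Suppose $T^*<\infty$. Apply the elliptic estimate in (\ref{korn}), with $\eta_*=\id$, to (\ref{eq}). Since $\|\nabla\xi\|_{L^\infty}$ is small, we obtain
\[
\|v\|_{W^{2,4}}\lesssim(1+K)(1+\|\eta\|_{W^{2,4}})+\|v_t\|_{H^1}.
\]
Both $K$ and $\|v_t\|_{H^1}$ belong to $L^2(0,T^*)$. By Gronwall's inequality, $(\eta,v)$ has a limit in $W^{2,4}\times H^1$ at $T^*$. The limiting map is admissible, because it is close to $\id$ in $W^{1,\infty}$. Theorem \ref{local} then continues the solution, a contradiction. This proves global existence and (i).

\emph{Step 3: convergence.} Every fast function now satisfies $\int_t^\infty\mathsf f\lesssim\eps(1+t)^{-\delta_0}$ for some $\delta_0>0$. So $\eta\to\eta_\infty$ in $W^{1,4}$ at this rate. The same rate holds uniformly for $J$ on $r\leq\frac12$, by Lemma \ref{int}, and for $m$ on $r\geq\frac12$. By (\ref{b2}),
\[
\rb|z|\lesssim\eps\rb\,e^{-c\pb t/2}+\int_{t/2}^\infty\mathsf f\lesssim\eps(1+t)^{-\min(\delta_0,1/\gamma)}.
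\]
This gives the convergence of $\rho_0/J$, after decreasing $\delta_0$.

By Lemma \ref{uniq}, $\rho_{Y(t)}$ and $\omega_\infty:=\omega(Y(t))$ do not depend on $t$. By (\ref{E0}) and the Lipschitz bound, $\zeta\to0$ uniformly. So $Y(t)\to\eta_\infty$ uniformly, and $\rho_\infty=\rho_{Y(t)}$. Moreover $|\omega(\eta)-\omega_\infty|\lesssim\cE_0^{1/2}$. The velocity estimate in (ii) thus follows from Lemmas \ref{low} and \ref{vt}.

By (\ref{mom}), the physical energy equals $\frac12\int\rho_0|v|^2+V(\eta)$. Hence $E(t)-E(\infty)=\cE_0(t)$, and (\ref{E0}) is the upper bound in (iii).

\emph{Step 4: optimality.} Take $\eta_0=\id$ and $v_0=0$. Let $\theta$ be small, smooth and radial, with $\int e^\theta\rb=\int\rb$ and with boundary value $\theta_1\neq0$. The solution is radial, $\ell=0$ and $\rho_\infty=\rb$. So $Y$ is the radial map carrying $e^\theta\rb$ to $\rb$, and it does not depend on $t$. Comparing the masses of thin outer shells gives $(1-|Y|)/d\to e^{\theta_1/(\alpha+1)}$ as $d\to0$. Therefore
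\[
J_Y=\frac{e^\theta\rb}{\rb\circ Y}\longrightarrow e^{\theta_1/(\alpha+1)}\neq1\qquad\text{as }d\to0 .
\]

Let $a(t)$ be the radius of the star, so that $a(t)\to1$. For the radial Eulerian velocity, (\ref{bc}) reads $\nu u_r+2\lambda u/a=0$. Thus $\dv u=\frac{4\mu}\nu\frac{a'}a$ on the boundary, and $J=a^{4\mu/\nu}\to1$ there. By (\ref{b1}), for $t\geq t_1$ and $r\geq\frac12$,
\[
|J(t,y)-J(t_1,y)|\lesssim\pb(y)\,t+t_1^{-\delta_0}.
\]
Fix $t_1$ large, and recall that $J(t_1,\cdot)$ is continuous. We find $c>0$ such that $|J-J_Y|\geq c$ on $\{\pb<c/t\}$ for all large $t$. Hence $|\nabla\zeta|\gtrsim c$ on this set, and (\ref{E0}) gives
\[
\cE_0(t)\gtrsim c^2\int_{\{\pb<c/t\}}\pb\ \geq\ c'\,t^{-(2-1/\gamma)}
\]
for some $c'>0$. This completes the proof.
\end{proof}

\end{document}
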